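\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{\underline{#1}}}
\newcommand{\prf}{\medskip\noindent\textbf{\underline{Proof}:} }

\title{A Counterexample to the Discrete Analogue of Minkowski's Second Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Betke, Henk and Wills conjectured that a $0$-symmetric convex body with successive minima $\lambda_1,\dotsc,\lambda_d$ contains at most $\prod_{i}\lfloor 2/\lambda_i+1\rfloor$ lattice points. This is known for $d\leqslant3$. We show that it is false in every sufficiently large dimension, by a factor exponential in $d$. Hence the exponential loss in the general estimates of Henk and Malikiosis cannot be avoided. The counterexamples are lattice polytopes for which the factors of the product take just two consecutive values, and these values can be arbitrarily large.
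\end{abstract}

\section{Introduction}

\noindent
Let $\mathcal{K}^d$ be the class of convex bodies in $\R^d$, that is, of compact convex sets with interior points, and let $\mathcal{K}_0^d$ consist of those with $K=-K$. A linear change of coordinates turns any lattice into $\Z^d$, so we work with this lattice only. The lattice point enumerator of $K$ is $G(K)=\#(K\cap\Z^d)$, its difference body is $\D K=K-K$, and its successive minima are
\[\lambda_i=\min\{\lambda>0\mid\dim(\tfrac{\lambda}{2}\D K\cap\Z^d)\geqslant i\},\qquad 1\leqslant i\leqslant d.\]
Here $\dim$ refers to the linear span. For $K\in\mathcal{K}_0^d$ we have $\frac12\D K=K$, and these are the classical minima.

Minkowski's second theorem gives the estimate
\begin{equation}\label{mink}
\vol(K)\leqslant\prod_{i=1}^d\frac{2}{\lambda_i}.
\end{equation}
Put $q_i(K)=\lfloor 2/\lambda_i+1\rfloor$. In 1993, Betke, Henk and Wills [BHW] proved that $G(K)\leqslant q_1(K)^d$ for $K\in\mathcal{K}^d_0$, and conjectured the stronger inequality
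\begin{equation}\label{bhw}
G(K)\leqslant\prod_{i=1}^d q_i(K),
\end{equation}
which contains \eqref{mink} as a limiting case. They settled the case $d=2$. Malikiosis [M1] extended the conjecture to all of $\mathcal{K}^d$ and proved it for $d\leqslant3$; he later proved it for ellipsoids of any dimension [M2]. Xue [X] recently obtained another proof for $d=3$. For $d\geqslant4$ the conjecture has remained open (see [WX]).

The general results are conveniently expressed through the ratio
\[R(K)=\frac{G(K)}{q_1(K)\dotsm q_d(K)}.\]
Henk [H] showed that $R(K)\leqslant2^{d-1}$ on $\mathcal{K}_0^d$, and his method gives \eqref{bhw} whenever each $q_{i+1}(K)$ divides $q_i(K)$. By [M1, Theorem 3.1.2],
\begin{equation}\label{mal}
R(K)\leqslant\frac4e\,3^{(d-1)/2}\ \text{ on }\mathcal{K}^d,\qquad
R(K)\leqslant\frac4e\left(\frac{40}{9}\right)^{(d-1)/3}\ \text{ on }\mathcal{K}_0^d.
\end{equation}
Freyer and Lucas [FL] proved $G(K)\leqslant\prod_i(2/\lambda_i+d)$, and Wang and Xue [WX] improved this to $\prod_i(2/\lambda_i+i)$. Tointon [T] proved $G(K)\leqslant(1+\lambda_d/2)^d\prod_i 2/\lambda_i$ for $\lambda_d\leqslant2$. In particular, for an integer $q\geqslant2$,
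\begin{equation}\label{toi}
R(K)\leqslant\exp\left(\frac{d}{q-1}\right)\qquad\text{if }q_d(K)\geqslant q.
\end{equation}

We disprove the conjecture, in its original symmetric form. Our main result, Theorem 4.2.1, states that for every sufficiently large odd $q$ and every $d\geqslant q^{7000}$ there is a lattice polytope $K\in\mathcal{K}^d_0$ with all $q_i(K)\in\{q,q+1\}$ and
\begin{equation}\label{main}
R(K)\geqslant\exp\left(\frac{d}{q^{7000}}\right).
\end{equation}
Thus \eqref{mal} is best possible apart from the base of the exponential, and \eqref{toi} apart from the power of $q$. The constants are explicit but very large: \eqref{bhw} fails for all $d\geqslant10^{10^{10}}$. We have not tried to optimize them.

Our starting point is an observation of Malikiosis [M1, Section 3.2]: slicing a convex body produces families of convex sets that are pairwise disjoint modulo $q_d(K)$. We go in the opposite direction. Section 2 provides the tools. In Section 3 we construct convex sets that are pairwise disjoint modulo $q$, although the numbers of residue classes modulo $q+1$ that they meet add up to more than the number of all classes. In Section 4 we assemble these sets into a single convex body of higher dimension.

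\section{Some auxiliary lemmata}

\noindent
Throughout, $q$ is a positive integer and
\[Q=q+1.\]
Two sets $A,A'\subset\R^d$ are \emph{disjoint modulo $r$} if $(A-A')\cap r\Z^d=\varnothing$. A subset of $\Z^d$ is a \emph{partial residue system} if its points are pairwise incongruent modulo $Q\Z^d$. It is a \emph{complete residue system} if moreover it has $Q^d$ points. These two terms always refer to the modulus $Q$.

We write convex combinations as expectations: the points of $\conv A$ are the means $\E w$ of random variables $w$ with values in $A$. All probability spaces are finite, and each outcome has positive probability.

For a positive integer $r$ put $\rho_r(K)=\dim(\D K\cap r\Z^d)$.

\stmt{Lemma 2.1} \textit{For $K\in\mathcal{K}^d$, the number of indices $i$ with $q_i(K)>r$ equals $\rho_r(K)$. The numbers $q_i(K\times K')$ are, with multiplicities, those of $K$ together with those of $K'$. In particular, $R(K\times K')=R(K)R(K')$.}

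\prf The inequality $q_i(K)>r$ is equivalent to $\lambda_i\leqslant2/r$, hence to $\dim(\frac1r\D K\cap\Z^d)\geqslant i$. For products, note that $\D(K\times K')=\D K\times\D K'$ and that both factors contain the origin. So $\rho_r(K\times K')=\rho_r(K)+\rho_r(K')$ for every $r$. $\square$

\medskip
The next lemma shows that a convex set can avoid $q\Z^k$ and still meet all but $k+1$ classes modulo $Q$. The proof uses Scarf's maximal lattice-free simplices with generic facet normals [BHS]. A link between the boundary points of a maximal lattice-free set and the missing classes appears in [X], for $k=q=2$. Put
\[q_*(k)=4k(20k)^{k^2}.\]

\stmt{Lemma 2.2} \textit{Let $k\geqslant1$ and $q\geqslant q_*(k)$. There is a partial residue system $H\subset\Z^k\cap[-Q^2,Q^2]^k$ such that
\[\#H=Q^k-(k+1)\qquad\text{and}\qquad\conv H\cap q\Z^k=\varnothing.\]}

\prf Fix a transcendental number $\delta\in[\frac1{20k},\frac1{10k}]$, so that $\sum_{e\geqslant1}\delta^e\leqslant\frac1{9k}$. Define
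\[\ell_i(x)=x_i+\sum_{j=1}^k\delta^{(i-1)k+j}x_j\quad(1\leqslant i\leqslant k),\qquad \ell_0=-(\ell_1+\dotsb+\ell_k).\]
Each of these $k+1$ linear forms is injective on $\Z^k$, and
\begin{equation}\label{norm}
\tfrac89\|x\|_\infty\leqslant\max_{1\leqslant i\leqslant k}|\ell_i(x)|\leqslant\tfrac{10}9\|x\|_\infty.
\end{equation}
For $c=(c_0,\dotsc,c_k)\in\R^{k+1}$ let
\[\sigma(c)=c_0+\dotsb+c_k,\qquad S(c)=\{x\in\R^k\mid\ell_i(x)<c_i\text{ for }0\leqslant i\leqslant k\}.\]
When $\sigma(c)>0$, the set $S(c)$ is a nonempty open simplex. Call $c$ \emph{free} if $S(c)\cap\Z^k=\varnothing$. The free vectors form a closed set, and some of them have $\sigma(c)>0$.

Every free vector satisfies $\sigma(c)\leqslant2k$. To see this, solve $\ell_i(x)=c_i-1$ for $1\leqslant i\leqslant k$ and round $x$ to a nearest lattice point $z$. By \eqref{norm}, $c_i-2<\ell_i(z)<c_i$ for $1\leqslant i\leqslant k$. As $c$ is free, $c_0\leqslant\ell_0(z)<2k-c_1-\dotsb-c_k$.

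Call a free vector $c$ \emph{maximal} if $\sigma(c)>0$ and no other free vector dominates it coordinatewise. By compactness, each free vector with $\sigma>0$ is dominated by a maximal one. Let $c$ be maximal. Any increase of $c_i$ brings a lattice point into the simplex, so there is $v^i\in\overline{S(c)}\cap\Z^k$ with $\ell_i(v^i)=c_i$. By injectivity of the forms, $v^0,\dotsc,v^k$ are the only lattice points of $\overline{S(c)}$. On this simplex $c_i-\sigma(c)\leqslant\ell_i\leqslant c_i$, so \eqref{norm} gives $\|v^i-v^0\|_\infty\leqslant9k/4$. Furthermore,
\[\sigma(c)=\sum_{i=1}^k\ell_i(v^i-v^0).\]
This is an integer polynomial in $\delta$ of degree at most $k^2$, whose non-constant coefficients are exactly the coordinates of the vectors $v^i-v^0$.

Compare two maximal vectors $c,c'$. If they have the same tuple $(v^i-v^0)_i$, then $c'_i=c_i+\ell_i(z)$ for all $i$, with a single $z\in\Z^k$. Otherwise $\sigma(c)-\sigma(c')$ is a nonzero integer polynomial in $\delta$ with non-constant coefficients at most $9k/2$ in absolute value. If its lowest term has degree $e$, the higher terms contribute at most $\delta^e/2$. Therefore
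\begin{equation}\label{gap}
|\sigma(c)-\sigma(c')|\geqslant\frac{\delta^{k^2}}{2}\geqslant\frac{2k}{q_*(k)}>\frac{2k}{Q}.
\end{equation}
In particular $\sigma$ takes finitely many values on maximal vectors. Fix a maximal $c$ for which $\sigma(c)$ is largest. After a lattice translation we have $v^0=0$.

Suppose that a class $u+Q\Z^k$, $u\in\Z^k$, misses $qS(c)$. Then the vector with coordinates $(qc_i-\ell_i(u))/Q$ is free. Its coordinate sum is $\frac qQ\sigma(c)$, which is positive and at least $\sigma(c)-2k/Q$. By \eqref{gap} and the choice of $c$, a maximal vector that dominates it has the form $(c_i+\ell_i(z))_i$ with $z\in\Z^k$. The domination reads
\[\ell_i(-u-Qz)\leqslant c_i\qquad(0\leqslant i\leqslant k),\]
so $-u-Qz$ is one of $v^0,\dotsc,v^k$. Hence $qS(c)$ misses at most $k+1$ classes. It is convex, avoids $q\Z^k$ and lies in $[-Q^2,Q^2]^k$, so we can choose $H$ inside it. $\square$

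\medskip
We now construct two complete residue systems whose mixtures meet $q\Z^9$ only for very special proportions. The recursion \eqref{rec} below is that of a radix expansion in base $Q$, familiar from the theory of self-affine tiles [LW].

\stmt{Lemma 2.3} \textit{Let $q\geqslant9$. There are complete residue systems $D_0,D_1\subset\Z^9$ with the following property. Let $(\beta,w)$ be a random pair with $\beta\in\{0,1\}$ and $w\in D_\beta$, such that $\E w\in q\Z^9$. Then there are $\theta_0,\dotsc,\theta_4\in[0,1]$ and $s_1,\dotsc,s_4\in\{0,1\}$ with $\theta_0=\E\beta$ and
\begin{equation}\label{rec}
Q\theta_{j-1}=qs_j+\theta_j\qquad(1\leqslant j\leqslant4).
\end{equation}}

\prf Write the points of $\R^9$ as $(t,x,y)\in\R\times\R^4\times\R^4$. Let $W=\{0,q\}^4$, and define $\tau_\beta:W\to\Z^4$ by
\[\tau_\beta(q\xi)=Q\,(\beta,\xi_1,\xi_2,\xi_3)-(\xi_1,\xi_2,\xi_3,\xi_4),\qquad\xi\in\{0,1\}^4.\]
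This point lies in $[-1,Q]^4$ and is congruent to $q\xi$ modulo $Q$. We obtain $D_\beta$ from the cube $\{0,\dotsc,q\}^9$ by the following replacements:
\[\begin{array}{lll}
\text{(a)}&(0,x,y)\longmapsto(Q,x,y)&\text{if }x\in W,\ y\notin W,\\
\text{(b)}&(q,x,y)\longmapsto(-1,x,y)&\text{if }x\notin W,\ y\in W,\\
\text{(c)}&(0,x,y)\longmapsto(0,x,\tau_\beta(y))&\text{if }x,y\in W,\\
\text{(d)}&(q,x,y)\longmapsto(q,\tau_\beta(x),y)&\text{if }x,y\in W.
\end{array}\]
Every point stays in its class modulo $Q$, so $D_\beta$ is a complete residue system. It lies in $[-1,Q]^9$, so the hypothesis forces $\E w\in\{0,q\}^9$. The affine map $(t,x,y)\mapsto(q-t,y,x)$ preserves $D_0$, $D_1$ and $q\Z^9$. We may therefore assume that the first coordinate of $\E w$ is $0$.

Consider the convex functions
\[\varphi(x)=\sum_{l=1}^4\max(-x_l,\,x_l-q),\qquad\Phi(t,x,y)=\varphi(x)-\frac t2.\]
The function $\varphi$ vanishes on $W$, is at most $-1$ on $\{0,\dotsc,q\}^4\setminus W$, and is at most $4$ on $[-1,Q]^4$. A point of the cube that was not replaced has $t>0$ or $x\notin W$, so $\Phi<0$ there. On the new points of types (a), (b), (d), the function $\Phi$ is at most $-Q/2$, $-1/2$, $4-q/2$ respectively, and all three numbers are negative. On those of type (c) it vanishes. Since
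\[0=\Phi(\E w)\leqslant\E\,\Phi(w),\]
the point $w$ is always of type (c).

Its last component is thus $y=Q(\beta,\xi_1,\xi_2,\xi_3)-\xi$ for a random $\xi\in\{0,1\}^4$. Write $\E y=q(s_1,\dotsc,s_4)$, and put $\theta_0=\E\beta$ and $\theta_j=\E\xi_j$. Taking expectations gives \eqref{rec}. $\square$

\medskip
The last lemma is a variant of the Cayley embedding, in which several sets are placed over the vertices of a simplex. We replace each vertex by a set that represents almost all classes modulo $r$, so that the added dimensions cost almost nothing in the count of lattice points.

Let $r\geqslant2$ be an integer, $I$ a finite nonempty set, $0<\varepsilon<1/\#I$, and $M\geqslant r^2\varepsilon^{-4}$ an integer. Split the coordinates of $\R^{M\#I}$ into blocks of length $M$, indexed by $I$. Let $T$ be the set of those points of $\{0,\dotsc,r-1\}^{M\#I}$ in which the mean of every block is within $\varepsilon/2$ of $(r-1)/2$. For $i\in I$ let
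\[T_i=T+\mathbf{1}_i\subset[0,r]^{M\#I},\]
where $\mathbf{1}_i$ equals $1$ on block $i$ and $0$ elsewhere. We call the sets $T_i$ the \emph{tags of modulus $r$ for $I$}.

\stmt{Lemma 2.4} \textit{We have $\#T_i\geqslant(1-\varepsilon)r^{M\#I}$. Moreover, let $(\iota,t)$ and $(\iota',t')$ be random pairs with $\iota,\iota'\in I$, $t\in T_\iota$ and $t'\in T_{\iota'}$.
\begin{description}
\item[(i)] If $\E t=\E t'$, then $|\PP(\iota=i)-\PP(\iota'=i)|\leqslant\varepsilon$ for all $i\in I$.
\item[(ii)] If $\E t-\E t'$ is a nonzero vector of $r\Z^{M\#I}$, then $\iota$ and $\iota'$ are constant and different.
\end{description}}

\prf For a uniformly chosen point of the cube, the mean of a block has variance less than $r^2/(12M)$. By Chebyshev's inequality, the proportion of points outside $T$ is at most $\#I\cdot r^2/(3M\varepsilon^2)<\varepsilon$.

Put $\alpha_i=\PP(\iota=i)$ and $\alpha_i'=\PP(\iota'=i)$. Then
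\[\E t-\E t'=v+\sum_{i\in I}(\alpha_i-\alpha'_i)\mathbf{1}_i,\qquad v\in\conv T-\conv T.\]
The coordinates of $v$ lie in $[-(r-1),r-1]$, and its block means lie in $[-\varepsilon,\varepsilon]$. So if block $i$ of $\E t-\E t'$ vanishes, then $|\alpha_i-\alpha'_i|\leqslant\varepsilon$. This proves (i). If instead that block contains a nonzero multiple of $r$, then $|\alpha_i-\alpha'_i|=1$.

In case (ii), one of these two alternatives holds for each index, and the second holds for some $i$. Say $\alpha_i=1$ and $\alpha'_i=0$. Some $i'\neq i$ has $\alpha'_{i'}\geqslant1/\#I>\varepsilon$. Since $\alpha_{i'}=0$, the second alternative holds for $i'$ too, and $\alpha'_{i'}=1$. $\square$

\section{Convex sets that are disjoint modulo $q$}

\noindent
From now on we fix
\[N=2^{10}=1024,\qquad k=9\cdot64=576,\qquad q_*=q_*(576),\]
and assume $q\geqslant q_*$. The family to be constructed has one large member, which misses a fraction $1/Q$ of the classes modulo $Q$. It leaves room for small members in $N$ parallel hyperplanes. In each hyperplane, the small members will account for a fraction of nearly $1/((k+1)Q)$. The gain exceeds the loss because $N>k+1$.

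\subsection{One large set}

\noindent
Let $B=\{N+1,\dotsc,2N\}$, and let $Y$ be the union of the four disjoint sets
\[Y_0=\{2N+1,\dotsc,q-N\},\qquad Y_1=\{-N,\dotsc,-1\},\]
\[Y_2=\{1,\dotsc,N\},\qquad Y_3=(Q+1)B.\]
Then $Y$ has $q$ elements, one in each nonzero class modulo $Q$.

For $\nu=1,2,3$ the set $Y_\nu$ is an arithmetic progression, which we write as $\{g_\nu+h_\nu l\mid0\leqslant l<N\}$. For $0\leqslant i\leqslant9$ and $e\in\{0,1\}$, let $Y_{\nu,i,e}$ consist of those terms for which the coefficient of $2^i$ in the binary expansion of $l$ is $e$. Let $\mathcal{F}$ be the family formed by these $60$ sets together with $Y_0,\dotsc,Y_3$. Using the sets of Lemma 2.3 and the indicator functions $1_F$, define
\[D(a)=\prod_{F\in\mathcal{F}}D_{1_F(a)}\subset\Z^{k},\qquad a\in Y.\]
Each $D(a)$ is a complete residue system.

\stmt{Lemma 3.1.1} \textit{The convex hull of $\bigcup_{a\in Y}\{a\}\times D(a)$ contains no point of $(B+q\Z)\times q\Z^k$.}

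\prf Suppose that $(a,w)$ is a random pair with $a\in Y$, $w\in D(a)$, $\E w\in q\Z^k$ and $\E a\in b+q\Z$, where $b\in B$. Apply Lemma 2.3 to each of the $64$ factors. We obtain functions $\theta_0,\dotsc,\theta_4:\mathcal{F}\to[0,1]$ and $s_1,\dotsc,s_4:\mathcal{F}\to\{0,1\}$ that satisfy \eqref{rec}, with $\theta_0(F)=\PP(a\in F)$.

Call a function $f:\mathcal{F}\to[0,1]$ \emph{consistent} if
\[\sum_{\nu=0}^3f(Y_\nu)-1=0,\qquad f(Y_{\nu,i,0})+f(Y_{\nu,i,1})-f(Y_\nu)=0\]
for all $1\leqslant\nu\leqslant3$ and $0\leqslant i\leqslant9$. Clearly $\theta_0$ is consistent. Assume that $\theta_{j-1}$ is consistent, and let $A(f)$ be the left side of any one of these equations. As $A$ is affine and $Q=q+1$, equation \eqref{rec} gives $qA(s_j)+A(\theta_j)=0$. Here $A(s_j)$ is an integer and $|A(\theta_j)|\leqslant3<q$, so both vanish. By induction, all $\theta_j$ and $s_j$ are consistent.

Let $a^*\in[2N+1,q-N]$ be the conditional mean of $a$ given $a\in Y_0$. If that event is empty, put $a^*=2N+1$. Define the linear functional
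\[\pi(f)=a^*f(Y_0)+\sum_{\nu=1}^3\Bigl(g_\nu f(Y_\nu)+h_\nu\sum_{i=0}^92^if(Y_{\nu,i,1})\Bigr).\]
Then $\pi(\theta_0)=\E a$. For consistent $f$, the inner sum lies between $0$ and $(N-1)f(Y_\nu)$, so
\[\pi(f)\in\conv Y=[-N,2N(q+2)].\]
If in addition $f$ takes only the values $0$ and $1$, then $\pi(f)\in\{a^*\}\cup Y_1\cup Y_2\cup Y_3$.

Define real numbers $a_j,z_j,u_j$ by
\[a_j=\pi(s_j),\qquad\pi(\theta_j)=b+qz_j,\qquad u_j=b-z_j.\]
By assumption $z_0$ is an integer. Since $q>3N$, we have $-1<z_j<2N+1$, and therefore
\begin{equation}\label{range}
-N<u_j<2N+1.
\end{equation}
Applying $\pi$ to \eqref{rec} and dividing by $q$, we find
\begin{equation}\label{digit}
a_j=u_j+Qz_{j-1}\qquad(1\leqslant j\leqslant4).
\end{equation}

Suppose that $z_{j-1}$ is an integer. The interval $[2N+1,q-N]$ does not meet $(-N,2N+1)+Q\Z$, so $a_j\neq a^*$ by \eqref{range} and \eqref{digit}. Hence $a_j\in Y$, and $u_j$ and $z_j$ are integers. By induction this holds for $j=1,\dotsc,4$. As $Y$ contains no multiple of $Q$, we conclude that
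\begin{equation}\label{nonzero}
u_j\neq0\qquad(1\leqslant j\leqslant4).
\end{equation}
The only element of $Y$ congruent to $u_j$ modulo $Q$ is $(Q+1)u_j$ if $u_j\in B$, and $u_j$ itself otherwise. By \eqref{digit}, $z_{j-1}=u_j$ in the first case and $z_{j-1}=0$ in the second. Thus
\[u_{j-1}=\begin{cases}b-u_j&\text{if }u_j\in B,\\ b&\text{if }u_j\notin B,\end{cases}\qquad(1\leqslant j\leqslant4).\]
If $u_4\in B$, then $u_3=b-u_4<N$, so $u_3\notin B$. In any case, then, there is $j\in\{3,4\}$ with $u_j\notin B$. It follows that $u_{j-1}=b\in B$ and $u_{j-2}=0$, which contradicts \eqref{nonzero}. $\square$

\subsection{Many small sets}

\noindent
Let $n=Q^k$ and $m=1+kn$. Write the points of $\R^m$ as $x=(a,x^1,\dotsc,x^n)$, with $a\in\R$ and $x^i\in\R^k$. Let $H$ be the set of Lemma 2.2, let $C=\{0,\dotsc,q\}^k$, and define
\begin{align*}
X_0&=\bigcup_{a\in Y}\{a\}\times D(a)^n,\\
X_{b,i}&=\{b\}\times H^{i-1}\times\{0\}\times C^{n-i}\qquad(b\in B,\ 1\leqslant i\leqslant n).
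\end{align*}
We denote this family by $(X_j)_{j\in J}$. It has $1+Nn\leqslant Q^{k+1}$ members, all contained in $[-Q^2,Q^2]^m$.

\stmt{Theorem 3.2.1} \textit{The sets $X_j\subset\Z^m$ have the following properties.
\begin{description}
\item[(i)] Their convex hulls are pairwise disjoint modulo $q$.
\item[(ii)] Each $X_j$ is a partial residue system, and so is its image under each projection $x\mapsto(a,x^i)$.
\item[(iii)] $\displaystyle\sum_{j\in J}\#X_j\geqslant\Bigl(1+\frac{3}{4Q}\Bigr)Q^m$.
\end{description}}

\prf The projection $x\mapsto(a,x^i)$ maps $X_{b,i}$ to the point $(b,0)$, and $\conv X_0$ to the convex hull in Lemma 3.1.1. So $\conv X_0$ and $\conv X_{b,i}$ are disjoint modulo $q$. Now take two different sets $X_{b,i}$ and $X_{b',i'}$. If $b\neq b'$, their first coordinates are incongruent modulo $q$. Otherwise we may assume $i<i'$. Then $x^i=0$ on $\conv X_{b,i}$, while on $\conv X_{b',i'}$ the component $x^i$ lies in $\conv H$, which avoids $q\Z^k$. This proves (i).

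Property (ii) holds because $Y$, $D(a)$, $H$ and $C$ are partial residue systems.

For (iii), we have $Q^m=Qn^n$, $\#X_0=qn^n$ and $\#X_{b,i}=(n-577)^{i-1}n^{n-i}$. Hence
\begin{align*}
\frac1{n^n}\sum_{j\in J}\#X_j&=q+\frac{1024}{n}\sum_{i=1}^n\Bigl(1-\frac{577}{n}\Bigr)^{i-1}\\
&\geqslant q+\frac{1024}{577}\bigl(1-e^{-577}\bigr)>q+\frac74=Q+\frac34.\quad\square
\end{align*}

\section{Counterexamples to inequality (\ref{bhw})}

\subsection{The general case}

\noindent
We attach two kinds of tags to the points of the sets $X_j$. A tag of modulus $q$ records the index $j$. Tags of modulus $Q$ prevent any two points of the resulting convex hull from being congruent modulo $Q$.

\stmt{Theorem 4.1.1} \textit{For every $q\geqslant q_*$ there are $d\leqslant Q^{6358}$ and a lattice polytope $P\in\mathcal{K}^d$ such that $q_i(P)\in\{q,q+1\}$ for all $i$, and
\[G(P)\geqslant\Bigl(1+\frac1{2Q}\Bigr)\prod_{i=1}^dq_i(P).\]}

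\prf Let $X$ be the union of the sets $X_j$, which are pairwise disjoint. For $x=(a,x^1,\dotsc,x^n)\in X_j$ put
\[\kappa_0(x)=j,\qquad\kappa_i(x)=(j,a,x^i)\quad(1\leqslant i\leqslant n),\]
and let $I_i=\kappa_i(X)$. By Theorem 3.2.1(ii), $\#I_i\leqslant\#J\cdot Q^{k+1}\leqslant Q^{2k+2}$. Take
\[\varepsilon=Q^{-2k-4},\qquad M=(q-1)Q^{8k+18}.\]
With these parameters, let $(T^0_\iota)$ be the tags of modulus $q$ for $I_0=J$, and for $1\leqslant i\leqslant n$ let $(T^i_\iota)$ be the tags of modulus $Q$ for $I_i$. Define
\[Z=\bigcup_{x\in X}\{x\}\times T^1_{\kappa_1(x)}\times\dotsb\times T^n_{\kappa_n(x)}\times T^0_{\kappa_0(x)},\qquad P=\conv Z.\]
The last factor has $d_2=M\#J$ coordinates. The others together have $d_1=m+M\sum_{i=1}^n\#I_i$ coordinates. So
\[d=d_1+d_2\leqslant3Q^{11k+21}\leqslant Q^{6358}.\]
By Lemma 2.4 and Theorem 3.2.1(iii), and because $(n+1)\varepsilon\leqslant Q^{-3}$,
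\begin{equation}\label{count}
\#Z\geqslant(1-\varepsilon)^{n+1}\Bigl(1+\frac3{4Q}\Bigr)Q^{d_1}q^{d_2}\geqslant\Bigl(1+\frac1{2Q}\Bigr)Q^{d_1}q^{d_2}.
\end{equation}

We claim that $\rho_q(P)\leqslant d_1$, $\rho_Q(P)=0$ and $\rho_{q-1}(P)=d$. The last equality implies that $P$ has interior points. By Lemma 2.1, the claim then says that each $q_i(P)$ equals $q$ or $Q$, and that at most $d_1$ of them equal $Q$. In view of \eqref{count}, this proves the theorem.

Every $v\in\D P$ is the difference of the means of two random points
\[(x,t^1,\dotsc,t^n,t^0)\qquad\text{and}\qquad(\tilde x,\tilde t^1,\dotsc,\tilde t^n,\tilde t^0)\]
of $Z$. We use this notation for the first two parts of the claim.

\medskip\noindent
\underline{$\rho_q(P)\leqslant d_1$}: Let $v\in\D P\cap q\Z^d$, and suppose that $\E t^0\neq\E\tilde t^0$. By Lemma 2.4(ii), there are $j\neq j'$ such that $x$ always lies in $X_j$ and $\tilde x$ always lies in $X_{j'}$. As $\E x-\E\tilde x\in q\Z^m$, this contradicts Theorem 3.2.1(i). So the last $d_2$ coordinates of $v$ vanish.

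\medskip\noindent
\underline{$\rho_Q(P)=0$}: Let $v\in\D P\cap Q\Z^d$. The last $d_2$ coordinates of $v$ lie in $[-q,q]$, so they vanish. By Lemma 2.4(i),
\begin{equation}\label{close}
|\PP(x\in X_j)-\PP(\tilde x\in X_j)|\leqslant\varepsilon\qquad(j\in J).
\end{equation}
Fix $i$ with $1\leqslant i\leqslant n$, and suppose that $\E t^i\neq\E\tilde t^i$. By Lemma 2.4(ii), the triples $\kappa_i(x)$ and $\kappa_i(\tilde x)$ are constant and different. By \eqref{close} they have the same first entry $j$. Thus $(a,x^i)$ and $(\tilde a,\tilde x^i)$ are two different points of the projection of $X_j$. They are congruent modulo $Q$, because $v\in Q\Z^d$. This contradicts Theorem 3.2.1(ii).

Hence $\E t^i=\E\tilde t^i$. By Lemma 2.4(i), the distributions of $\kappa_i(x)$ and $\kappa_i(\tilde x)$ differ by at most $\varepsilon$ at each point of $I_i$. Therefore
\[\|\E(a,x^i)-\E(\tilde a,\tilde x^i)\|_\infty\leqslant\varepsilon\cdot\#I_i\cdot Q^2\leqslant1.\]
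This difference lies in $Q\Z^{k+1}$, so it is zero. Since $i$ was arbitrary, $v=0$.

\medskip\noindent
\underline{$\rho_{q-1}(P)=d$}: Consider a tag of modulus $r\in\{q,Q\}$. It omits less than a fraction $1/r$ of its cube, so in each coordinate direction it contains a full row of $r$ consecutive lattice points. Hence $(q-1)e\in\D P$ for each of the last $d-m$ standard basis vectors $e$. It remains to find, for each standard basis vector $e$ of $\R^m$, a vector of $\D P\cap(q-1)\Z^d$ whose component in $\R^m$ is $(q-1)e$.

There are $x,\tilde x\in X_0$ with $x-\tilde x=(q-1)e$: take $\tilde x=(-N,1,\dotsc,1)$. Indeed, $q-1-N\in Y$, and both $D_0$ and $D_1$ contain $(1,\dotsc,1)$ as well as every point obtained from it by changing one coordinate to $q$. The points $x,\tilde x$ have the same tag of modulus $q$, so in the last factor we can choose the same point for both.

For $1\leqslant i\leqslant n$, let $t^*$ be a point in the space of the tags $T^i_\iota$, each block of which contains the values $1,\dotsc,q-1$ equally often. It exists because $q-1$ divides $M$. Given $\iota\in I_i$, change the entries $1$ in block $\iota$ to $q$. The resulting point lies in $T^i_\iota$, since after subtracting $\mathbf{1}_\iota$ all its entries lie in $\{1,\dotsc,q-1\}$ and all its block means equal $q/2=(Q-1)/2$. So each $T^i_\iota$ contains a point congruent to $t^*$ modulo $q-1$. Choosing these points, we extend $x$ and $\tilde x$ to points of $Z$ that are congruent modulo $q-1$. Their difference is the required vector. $\square$

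\subsection{The $0$-symmetric case}

\noindent
Cartesian powers of $P$ make the excess exponentially large. One further dimension then suffices to restore symmetry.

\stmt{Theorem 4.2.1} \textit{Let $q\geqslant q_*$ be odd, and let $d\geqslant q^{7000}$. There is a lattice polytope $K\in\mathcal{K}^d_0$ such that $q_i(K)\in\{q,q+1\}$ for all $i$, and
\[G(K)\geqslant\exp\left(\frac{d}{q^{7000}}\right)\prod_{i=1}^d\left\lfloor\frac{2}{\lambda_i}+1\right\rfloor.\]}

\prf Let $P$ be the polytope of Theorem 4.1.1, and let $p\leqslant Q^{6358}$ be its dimension. After a lattice translation, $0\in P$. Put $\nu=\lfloor(d-1)/p\rfloor\geqslant d/(2p)$ and
\[L=P^\nu\times[0,q-1]^{d-1-\nu p}\in\mathcal{K}^{d-1}.\]
The segment $[0,q-1]$ has $q_1=q$ and contains $q$ lattice points. By Lemma 2.1, all $q_i(L)$ lie in $\{q,Q\}$ and $R(L)\geqslant(1+\frac1{2Q})^\nu$. With $h=(q-1)/2$, define the $0$-symmetric lattice polytope
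\[K=\conv\bigl((L\times\{h\})\cup((-L)\times\{-h\})\bigr).\]
Its difference body $\D K=2K$ lies in the slab $|x_d|\leqslant q-1$. It meets the hyperplane $x_d=0$ in $\D L\times\{0\}$, and it contains $(0,\dotsc,0,q-1)$. So $\rho_r(K)=\rho_r(L)$ for $r\geqslant q$, and $\rho_{q-1}(K)=d$. By Lemma 2.1, the numbers $q_i(K)$ are those of $L$ together with one more copy of $q$. Since $G(K)\geqslant2G(L)$, we obtain
\[\log R(K)\geqslant\frac{\nu}{4Q}-\log q\geqslant\frac{d}{8Q^{6359}}-\log q\geqslant\frac{d}{q^{6400}}-\log q\geqslant\frac{d}{q^{7000}}.\quad\square\]

\stmt{Corollary 4.2.1} \textit{There is an absolute constant $\gamma>1$ such that for every $d\geqslant10^{10^{10}}$,
\[\gamma^d\leqslant\sup_{K\in\mathcal{K}_0^d}R(K)\leqslant\frac4e\left(\frac{40}9\right)^{(d-1)/3}.\]
In particular, the conjecture of Betke, Henk and Wills is false in all these dimensions.}

\prf The odd number $q=q_*+1=2304\cdot11520^{331776}+1$ is smaller than $10^{1350000}$, so $q^{7000}<10^{10^{10}}$. Apply Theorem 4.2.1 and take $\gamma=\exp(q^{-7000})$. The upper bound is \eqref{mal}. $\square$

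\medskip
We may also take $q$ as large as Theorem 4.2.1 permits. Since $\lambda_d\leqslant2/(q-1)$, this gives counterexamples with $\lambda_d=O(d^{-1/7000})$. So \eqref{bhw} cannot be rescued by assuming that all successive minima are smaller than an absolute constant.

\subsection{The simultaneous translation problem}

\noindent
Malikiosis [M1] proposed three statements, each of which would imply \eqref{bhw} in all dimensions. They are his Conjecture 3.2.1 on families of convex bodies, a positive answer to his simultaneous translation problem, and the discrete monotonicity property for all convex bodies. By Corollary 4.2.1, none of them holds in general. For the translation problem, Section 3 gives a direct counterexample with consecutive moduli.

\stmt{Corollary 4.3.1} \textit{For every $q\geqslant q_*$ there are finitely many convex bodies in some $\R^m$ that are pairwise disjoint modulo $q$, but cannot be made pairwise disjoint modulo $q+1$ by translating each of them by a lattice vector.}

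\prf Enlarge the compact sets $\conv X_j$ by a ball, small enough that they remain pairwise disjoint modulo $q$. Suppose that lattice translates of these bodies were pairwise disjoint modulo $Q$. By Theorem 3.2.1(ii), the corresponding translates of the $X_j$ would together form a partial residue system with $\sum_j\#X_j$ points. By Theorem 3.2.1(iii), this number exceeds $Q^m$, which is impossible. $\square$

\medskip
Our construction needs a very large dimension. It does not decide \eqref{bhw} for $d=4$, and the least dimension in which \eqref{bhw} fails remains to be determined.

\bigskip\noindent
\textbf{\underline{References}}

\medskip\noindent
[BHS] I. B\'ar\'any, R. Howe, and H. E. Scarf, \textit{The complex of maximal lattice free simplices}, Math. Programming 66 (1994), 273--281.

\medskip\noindent
[BHW] U. Betke, M. Henk, and J. M. Wills, \textit{Successive-minima-type inequalities}, Discrete Comput. Geom. 9 (1993), 165--175.

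\medskip\noindent
[FL] A. Freyer and E. Lucas, \textit{Interpolating between volume and lattice point enumerator with successive minima}, Monatsh. Math. 198 (2022), 717--740; arXiv:2105.13090.

\medskip\noindent
[H] M. Henk, \textit{Successive minima and lattice points}, Rend. Circ. Mat. Palermo (2) Suppl. 70 (2002), 377--384.

\medskip\noindent
[LW] J. C. Lagarias and Y. Wang, \textit{Integral self-affine tiles in $\R^n$. I. Standard and nonstandard digit sets}, J. London Math. Soc. (2) 54 (1996), 161--179.

\medskip\noindent
[M1] R.-D. Malikiosis, \textit{A discrete analogue for Minkowski's second theorem on successive minima}, Adv. Geom. 12 (2012), 365--380; arXiv:1001.3729.

\medskip\noindent
[M2] R.-D. Malikiosis, \textit{Lattice-point enumerators of ellipsoids}, Combinatorica 33 (2013), 733--744; arXiv:1202.3876.

\medskip\noindent
[T] M. Tointon, \textit{New bounds in the discrete analogue of Minkowski's second theorem}, Discrete Analysis 2024:7, 6 pp.

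\medskip\noindent
[WX] J. Wang and F. Xue, \textit{Bounds for lattice points in terms of volume and successive minima}, preprint (2026), arXiv:2610.41125.

\medskip\noindent
[X] F. Xue, \textit{The discrete monotonicity property in rank two}, preprint (2026), arXiv:2610.39026.

\end{document}
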